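\documentclass{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Rr}{\mathcal{R}}
\newcommand{\Px}{\mathcal{P}}
\newcommand{\Hi}{\mathrm{H}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]

\title{Desingularization of Point Vortices\\ with Prescribed Distribution of Vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every topologically nontrivial equilibrium of planar point vortices is approximated by steady Euler flows in which each vortex is a rearrangement of an arbitrarily prescribed square integrable function of one sign. The equilibrium may be a saddle point and may be degenerate. Only the areas of the vortices have to be small, with a threshold independent of the prescribed functions. The same holds for travelling configurations, and for rotating ones under a mild lower bound on the vorticity. Away from maxima of the Kirchhoff--Routh function the energy cannot be maximized, and for a general distribution there is no linearized problem to invert. We use instead a deformation that alternates a gradient flow for the positions with the Ekeland--Lasry proximal map for the shapes, on a convex set defined by reflection inequalities. As applications, we treat every isolated travelling configuration, every collinear configuration of corotating vortices, and the nondegenerate saddle points of the Robin function.
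\end{abstract}

\section{Introduction}

A classical theorem of Turkington \cite{Tur} reads as follows: \textsl{Let $D\subset\R^2$ be a smooth bounded domain. For small $\varepsilon>0$, the kinetic energy has a maximizer among the vortex patches in $D$ of area $\pi\varepsilon^2$ and unit circulation. The maximizers are steady solutions of the Euler equation, and as $\varepsilon\to0$ they concentrate at minimum points of the Robin function.}

This is the model result for the desingularization problem. The equilibria of $n$ point vortices are the critical points of the Kirchhoff--Routh function $W$, and one asks which of them are limits of steady Euler flows. The Euler equation preserves the distribution function of the vorticity, so the natural datum for each vortex is a class of rearrangements. In this paper we solve the problem for arbitrary classes and for all equilibria that are nontrivial in the sense of Morse theory.

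Two methods have been used so far. The first maximizes the energy. Burton \cite{Bur1,Bur2} developed it for general classes of rearrangements, and Elcrat and Miller \cite{EM} applied it to several concentrated vortices. See also \cite{CWZ} for general vorticity functions and \cite{Tur2} for rotating polygons. This method allows general distributions. However, it only reaches equilibria at which $W$ has a local maximum, possibly under symmetry or impulse constraints. Burton's mountain pass theorem \cite{Bur2} gives a further solution between two local maximizers, but does not place it near a given equilibrium.

The second method is perturbative and does reach saddle points. It has been carried out for vortex patches \cite{Wan,CPY,HW}, for power nonlinearities \cite{CLW} (following the variational work \cite{SVS}), and for certain $C^1$ profiles \cite{LWZ}. It requires inverting the linearization at a radial vortex. For a general distribution, the vorticity is merely a monotone function of the stream function. This function is itself unknown and may have a dense set of jumps. To our knowledge, it has remained open whether a given saddle point of $W$, even a nondegenerate one, can be desingularized in a prescribed class of rearrangements.

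Theorem~\ref{thm:euler} answers this question affirmatively. It applies to every isolated critical set of $W$ with nontrivial Conley index. The prescribed vorticities are only assumed to be in $L^2$, and their sizes need not be comparable. The smallness condition involves nothing but the areas of their supports. This last point seems to be new even at maxima of $W$, since the results known to us either rescale a fixed profile or impose a scale invariant $L^p$ bound. We make no claim about uniqueness or stability, nor about critical points of trivial index.

The proof has two parts. The first is an abstract result, Theorem~\ref{thm:abstract}, which finds constrained critical points by Wa\.zewski's retraction argument \cite{Con}. It uses the regularization of Ekeland and Lasry \cite{EL}. As in the work of Garz\'on and L\'opez-Mart\'inez \cite{GL}, the proximal map supplies continuity in the strong topology, while limits are taken in a weaker one.

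The second part is the choice of the constraint. We admit only shapes that decrease under reflection across every line missing a small disc. Such conditions go back to Alexandrov and are known to be preserved by some geometric flows \cite{CG,FK}. Here they give a lower bound on the slope of the stream function that depends only on the barycenter of the vortex. This makes the constraint inactive at a critical point, uniformly in the distribution. For nonlinear Schr\"odinger equations, concentration at saddle points without nondegeneracy of the profile was obtained by Byeon and Tanaka \cite{BT}, by a different deformation.

Section~\ref{sec:abstract} is devoted to the abstract theorem and Section~\ref{sec:euler} to the Euler equation. In Section~\ref{sec:appl} we apply the result to travelling, rotating and confined vortices. A Hessian computation is postponed to Appendix~\ref{app}.

\section{A critical point theorem with a convex constraint}\label{sec:abstract}

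Let $O\subset\R^m$ be open and $W\in C^\infty(O)$. The \emph{exit set} $N^-$ of a compact set $N\subset O$ consists of the points $z\in N$ for which the solution of $\dot\zeta=\nabla W(\zeta)$, $\zeta(0)=z$, lies outside $N$ at arbitrarily small positive times. Clearly $N^-\subset\partial N$.

\begin{definition}
A nonempty compact set $N\subset O$ is a \emph{nontrivial block} if $N^-$ is closed and is not a strong deformation retract of $N$.

Let $S$ be a nonempty compact set of critical points of $W$ on which $W$ is constant. We call $S$ \emph{essential} if each of its neighborhoods contains a nontrivial block $N$ such that $S\subset\operatorname{int}N$ and $\nabla W\ne0$ on $N\setminus S$.
\end{definition}

\begin{remark}\label{rem:essential}
Suppose that $S$ is as above and has a neighborhood with no other critical points. Then $S$ is an isolated invariant set of the gradient flow. By \cite{CE}, it has arbitrarily small compact neighborhoods $N$ with closed exit set, and the pointed homotopy type of $N/N^-$ is the Conley index of $S$ \cite{Con}. Hence $S$ is essential whenever its index is nontrivial. This covers two standard cases:
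\begin{enumerate}
\item[(i)] $S$ is an isolated zero of $\nabla W$ with nonzero Brouwer degree. Up to sign, the degree is the Euler characteristic of $(N,N^-)$.
\item[(ii)] $S$ is a closed connected nondegenerate critical manifold. The index is a Thom space over $S$, so it has nonzero reduced homology modulo $2$.
\end{enumerate}
\end{remark}

Let $\K$ be a nonempty, bounded, closed and convex subset of a Hilbert space $\Hi$, and let $N$ be a nontrivial block. We consider functionals $\Phi\in C^2(O\times\Hi)$ with the following properties:
\begin{enumerate}
\item[(H1)] $\|D^2\Phi\|\le M$ on $N\times\K$, for some $M>0$.
\item[(H2)] If $z_k\to z$ in $N$ and $\sigma_k\rightharpoonup\sigma$ weakly in $\K$, then $\Phi(z_k,\sigma_k)\to\Phi(z,\sigma)$ and $\nabla\Phi(z_k,\sigma_k)\to\nabla\Phi(z,\sigma)$ strongly.
\item[(H3)] There is a compact subset of $\operatorname{int}N$ outside which $\nabla_z\Phi(\cdot,\sigma)=\nabla W$ for all $\sigma\in\K$.
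\end{enumerate}

\begin{definition}
A point $(z,\sigma)\in N\times\K$ is \emph{critical} if
\begin{equation}\label{eq:critical}
\nabla_z\Phi(z,\sigma)=0,\qquad \langle\nabla_\sigma\Phi(z,\sigma),\tau-\sigma\rangle\le0\quad\text{for all }\tau\in\K.
\end{equation}
\end{definition}

These are the critical points, in the sense of Szulkin \cite{Szu}, of the sum of $-\Phi$ and the indicator function of $\K$.

\begin{theorem}\label{thm:abstract}
Assume {\rm(H1)--(H3)}. For every $\sigma_0\in\K$ there is a critical point $(z,\sigma)\in N\times\K$ with
\[
\Phi(z,\sigma)\ge\min_{N}\Phi(\cdot,\sigma_0).
\]
\end{theorem}

\subsection{Scheme of the proof}

It is tempting to eliminate $\sigma$ and study $z\mapsto\max_\K\Phi(z,\cdot)$. This function has corners wherever different maximizers give different values of $\nabla_z\Phi$. A min-max argument may stop at such a corner, where only an average of these values vanishes.

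We therefore let every point of $N$ carry its own $\sigma$, and increase $\Phi$ in the two variables alternately. Both steps are continuous and leave the points of $N^-$ fixed. Since $N$ cannot be deformed into $N^-$, some trajectories survive for arbitrarily many steps, and these pass near a critical point.

\subsection{The Ekeland--Lasry proximal map}

The first step is the map associated with the regularization of \cite[Lemma 7]{EL}, with $z$ as a parameter. We use it to produce Palais--Smale sequences as in \cite[Section 2.3]{GL}.

\begin{lemma}\label{lem:prox}
For $(z,\sigma)\in N\times\K$, the function $\tau\mapsto\Phi(z,\tau)-M\|\tau-\sigma\|^2$ has a unique maximizer $\hat\sigma=\Px(z,\sigma)$ in $\K$. The map $\Px$ is continuous in the norm topology, and
\begin{gather}
\Phi(z,\hat\sigma)\ge\Phi(z,\sigma)+M\|\hat\sigma-\sigma\|^2,\label{eq:gain}\\
\langle\nabla_\sigma\Phi(z,\hat\sigma),\tau-\hat\sigma\rangle\le2M\langle\hat\sigma-\sigma,\tau-\hat\sigma\rangle\quad\text{for all }\tau\in\K.\label{eq:vi}
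\end{gather}
\end{lemma}

\begin{proof}
By (H1) the function is strongly concave on $\K$, so it has a unique maximizer. Comparison with $\tau=\sigma$ gives \eqref{eq:gain}, and \eqref{eq:vi} is the first order condition.

Let $\hat\sigma'=\Px(z',\sigma')$. We take $\tau=\hat\sigma'$ in \eqref{eq:vi}, exchange the roles of the two points, and add. By (H1) this yields
\[
M\|\hat\sigma'-\hat\sigma\|\le2M\|\sigma'-\sigma\|+\|\nabla_\sigma\Phi(z',\hat\sigma)-\nabla_\sigma\Phi(z,\hat\sigma)\|,
\]
which proves continuity.
\end{proof}

\subsection{The stopped gradient flow}

For $(z,\sigma)\in N\times\K$, let $\zeta(t;z,\sigma)$ solve $\dot\zeta=\nabla_z\Phi(\zeta,\sigma)$ with $\zeta(0)=z$. Set
\[
T(z,\sigma)=\sup\{t\in[0,1]:\zeta([0,t];z,\sigma)\subset N\},\qquad A_t(z,\sigma)=\zeta(\min\{t,T(z,\sigma)\};z,\sigma).
\]

\begin{lemma}\label{lem:flow}
The map $A:[0,1]\times N\times\K\to N$ is continuous, and $A_t(z,\sigma)=z$ for $z\in N^-$. If $T(z,\sigma)<1$, then $A_1(z,\sigma)\in N^-$.
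\end{lemma}

\begin{proof}
By (H3), the exit set of $N$ for the field $\nabla_z\Phi(\cdot,\sigma)$ is $N^-$, whatever $\sigma$ is. This gives the last two assertions. It remains to see that $T$ is continuous.

It is upper semicontinuous because $N$ is closed. Suppose that $(z_k,\sigma_k)\to(z,\sigma)$ and $T(z_k,\sigma_k)\to t<T(z,\sigma)$. Then $A_1(z_k,\sigma_k)\in N^-$ for large $k$. As $N^-$ is closed, $\zeta(t;z,\sigma)\in N^-$, which contradicts $t<T(z,\sigma)$.
\end{proof}

\subsection{Retraction argument}

\begin{proof}[Proof of Theorem~\ref{thm:abstract}]
Starting from $z_0(w)=w$ and the constant map $\sigma_0$, define continuous maps of $w\in N$ by
\[
z_{j+1}=A_1(z_j,\sigma_j),\qquad\sigma_{j+1}=\Px(z_{j+1},\sigma_j).
\]
By Lemma~\ref{lem:flow}, each $z_k:N\to N$ is homotopic to the identity relative to $N^-$. The block is nontrivial, so for every $k$ there is $w_k\in N$ with $z_k(w_k)\notin N^-$.

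Evaluate all the maps at $w_k$. Points of $N^-$ do not move, so $z_j\notin N^-$ for $j\le k$, and therefore $T(z_j,\sigma_j)=1$ for $j<k$. Writing $\zeta_j=\zeta(\cdot\,;z_j,\sigma_j)$ and using \eqref{eq:gain}, we obtain
\[
\Phi(z_{j+1},\sigma_{j+1})-\Phi(z_j,\sigma_j)\ge\int_0^1|\dot\zeta_j|^2\,dt+M\|\sigma_{j+1}-\sigma_j\|^2,\qquad 0\le j<k.
\]
In particular, all these values of $\Phi$ are at least $\min_N\Phi(\cdot,\sigma_0)$.

By (H2), $\Phi$ is bounded on $N\times\K$. Hence the right-hand side is at most $C/k$ for some $j=j(k)$, with $C$ independent of $k$. For this $j$ and a suitable $t_k\in[0,1]$, the quantities
\[
|\nabla_z\Phi(\zeta_j(t_k),\sigma_j)|,\qquad|\zeta_j(t_k)-z_{j+1}|,\qquad\|\sigma_{j+1}-\sigma_j\|
\]
tend to zero as $k\to\infty$. Along a subsequence, $z_{j+1}\to z\in N$ and $\sigma_{j+1}\rightharpoonup\sigma\in\K$. Now (H2) gives $\nabla_z\Phi(z,\sigma)=0$ and the lower bound on $\Phi(z,\sigma)$. It also allows us to pass to the limit in \eqref{eq:vi}, whose right-hand side tends to zero. This proves \eqref{eq:critical}.
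\end{proof}

\section{The Euler equation with prescribed distribution of vorticity}\label{sec:euler}

Let $D\subset\R^2$ be open, and put
\[
\Gamma(x)=-\frac1{2\pi}\log|x|,\qquad G(x,x')=\Gamma(x-x')-h(x,x'),
\]
where $h\in C^\infty(D\times D)$ is symmetric and harmonic in each variable. Let $q\in C^\infty(D)$ satisfy $\Delta q=2\Omega$ for a constant $\Omega$. Writing $\nabla^\perp=(\partial_2,-\partial_1)$, we look for compactly supported $\omega\in L^2(D)$ such that
\begin{equation}\label{eq:euler}
\int_D\omega\,\nabla^\perp\psi\cdot\nabla\varphi\,dx=0\quad\text{for all }\varphi\in C_c^\infty(D),\qquad\psi=\int_DG(\cdot,x')\omega(x')\,dx'+q.
\end{equation}
If $G$ is the Green function of a bounded domain and $q=0$, this is the steady Euler equation. If $D=\R^2$ and $h=0$, a linear $q$ gives solutions travelling with velocity $-\nabla^\perp q$, and $q=\Omega|x|^2/2$ gives solutions rotating with angular velocity $\Omega$.

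Fix nonzero circulations $\kappa_1,\dots,\kappa_n$. The Kirchhoff--Routh function is defined on $n$-tuples of distinct points of $D$ by
\[
W(z)=\sum_{i<j}\kappa_i\kappa_jG(z_i,z_j)-\frac12\sum_i\kappa_i^2h(z_i,z_i)+\sum_i\kappa_iq(z_i).
\]
The prescribed vorticities are functions $\xi_1,\dots,\xi_n\in L^2(\R^2)$ with
\begin{equation}\label{eq:data}
\kappa_i\xi_i\ge0,\qquad\int\xi_i\,dx=\kappa_i,\qquad|\{\xi_i\ne0\}|=\pi\varepsilon_i^2<\infty.
\end{equation}
A \emph{rearrangement} of $\xi_i$ is a function of the same sign with the same distribution function. In a rotating frame we also require that
\begin{equation}\label{eq:rot}
\text{if }\Omega\kappa_i>0,\quad\text{then}\quad|\{|\xi_i|>2|\Omega|\}|\ge\tfrac12\pi\varepsilon_i^2.
\end{equation}

\begin{theorem}\label{thm:euler}
Let $S$ be an essential critical set of $W$ and let $r\in(0,1/8]$. There is $\varepsilon_0>0$, depending only on $G$, $q$, the circulations, $S$ and $r$, with the following property. If $\xi_1,\dots,\xi_n$ satisfy \eqref{eq:data}, \eqref{eq:rot} and $\max_i\varepsilon_i<\varepsilon_0$, then there are rearrangements $\omega_i$ of $\xi_i$ such that $\omega=\sum_i\omega_i$ solves \eqref{eq:euler}. Moreover:
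\begin{enumerate}
\item[(i)] The centers $z_i=\kappa_i^{-1}\int x\,\omega_i\,dx$ satisfy $\operatorname{dist}(z,S)<r$.
\item[(ii)] Up to null sets, $B(z_i,(1-2r)\varepsilon_i)\subset\{\omega_i\ne0\}\subset B(z_i,(1+2r)\varepsilon_i)$.
\item[(iii)] The discs $B(z_i,2\varepsilon_i)$ are disjoint subsets of $D$, and in each of them $\omega$ is a nondecreasing function of $\psi$.
\end{enumerate}
\end{theorem}

\begin{remark}
Condition \eqref{eq:rot} is void for steady and travelling flows. For rotating flows it holds automatically when $\xi_i$ is obtained by concentrating a fixed profile and $\varepsilon_i$ is small.
\end{remark}

\subsection{Functional framework}

Let $B=B(0,2)$. Functions on $B$ are extended by zero. We call $f\in L^2(B)$ a \emph{profile} if it is nonnegative and radially nonincreasing, $\int f=1$, and $\{f>0\}=B(0,1)$. We denote by $\Rr(f)$ the set of its rearrangements that vanish outside $B$.

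For a unit vector $e$ and $t\ge r$, we call $\Pi=\{y:y\cdot e<t\}$ an \emph{admissible} half-plane. The reflection across its boundary is $y^\Pi=y+2(t-y\cdot e)e$. Note that $|y^\Pi|>|y|$ for $y\in\Pi$. We consider the condition
\begin{equation}\label{eq:refl}
\sigma(y)\ge\sigma(y^\Pi)\quad\text{for a.e. }y\in\Pi,\text{ for every admissible }\Pi.
\end{equation}
Let $\K(f)$ be the closed convex hull in $L^2(B)$ of the elements of $\Rr(f)$ that satisfy \eqref{eq:refl}. It contains $f$. Every $\sigma\in\K(f)$ is a probability density, satisfies \eqref{eq:refl}, and has $\|\sigma\|_2\le\|f\|_2$. Finally, set
\[
I(\sigma)=\frac12\iint\Gamma(y-y')\sigma(y)\sigma(y')\,dy\,dy',\qquad b(\sigma)=\int y\,\sigma(y)\,dy,\qquad\lambda=\frac1{128\pi}.
\]

\begin{lemma}\label{lem:riesz}
$I(\sigma)\le I(f)$ for all $\sigma\in\K(f)$.
\end{lemma}

\begin{proof}
On $B(0,4)$, the kernel $\Gamma$ differs by a constant from the nonnegative, radially nonincreasing function $\frac1{2\pi}\log_+(4/|y|)$. The Riesz rearrangement inequality \cite[Theorem 3.7]{LL} therefore gives $\int\tau\,(\Gamma*\tau')\le2I(f)$ for all $\tau,\tau'\in\Rr(f)$. The claim follows by bilinearity and continuity.
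\end{proof}

The next estimate is the reason why $\varepsilon_0$ does not depend on the profiles.

\begin{lemma}\label{lem:hopf}
Let $\sigma\in\K(f)$ with $|b(\sigma)|\le r/2$. If $\Pi$ is admissible, $y\in\Pi$ and $y^\Pi\in B$, then
\[
\Gamma*\sigma(y)-\Gamma*\sigma(y^\Pi)\ge2\lambda r\,|y-y^\Pi|.
\]
\end{lemma}

\begin{proof}
Write $d(y)=t-y\cdot e$. The left-hand side equals
\[
\int_\Pi\frac1{4\pi}\log\frac{|y^\Pi-y'|^2}{|y-y'|^2}\,\big(\sigma(y')-\sigma(y'^{\,\Pi})\big)\,dy'.
\]
The last factor is nonnegative, and it vanishes unless $y'\in B$. For $y'\in\Pi\cap B$ we have
\[
|y^\Pi-y'|^2=|y-y'|^2+4d(y)d(y')\le16.
\]
Since $\log s\ge1-1/s$, the kernel is at least $d(y)d(y')/(16\pi)$. Moreover,
\[
\int_\Pi d(y')\big(\sigma(y')-\sigma(y'^{\,\Pi})\big)\,dy'=\int_{\R^2}d(y')\sigma(y')\,dy'=t-b(\sigma)\cdot e\ge\frac r2.
\]
As $|y-y^\Pi|=2d(y)$, the lemma follows.
\end{proof}

We now show that neither the passage to the convex hull nor condition \eqref{eq:refl} affects the maximization of suitable linear functionals. The use of the Laplacian to exclude level sets of positive measure follows Burton \cite{Bur2}. Recall that functions in $H^2(B)$ are continuous on $\overline B$.

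\begin{proposition}\label{prop:linear}
Let $f$ be a profile and let $\theta\in\R$. Assume that $\theta\le0$ or $|\{f>\theta\}|\ge\pi/2$. Let $u\in H^2(B)$ satisfy
\begin{equation}\label{eq:strict}
u(y)>u(y^\Pi)\quad\text{whenever $\Pi$ is admissible, $y\in\Pi$ and $y^\Pi\in B$}.
\end{equation}
Suppose that $\sigma$ maximizes $\tau\mapsto\int u\tau$ on $\K(f)$ and that $-\Delta u=\sigma-\theta$. Then $\sigma$ belongs to $\Rr(f)$, maximizes the same functional on $\Rr(f)$, and is a nondecreasing function of $u$. Moreover, up to null sets,
\begin{equation}\label{eq:support}
B(0,1-2r)\subset\{\sigma>0\}\subset B(0,1+2r).
\end{equation}
\end{proposition}

\begin{proof}
If $|y'|>|y|$, the perpendicular bisector of $y$ and $y'$ lies at distance $(|y'|^2-|y|^2)/(2|y'-y|)$ from the origin. Hence \eqref{eq:strict} implies that $u$ is strictly decreasing along each ray in $B\setminus B(0,r)$, and that
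\begin{equation}\label{eq:order}
u(y)>u(y')\quad\text{for all }y,y'\in B\text{ with }|y'|\ge|y|+2r.
\end{equation}

\emph{Step 1: the mass of the superlevel sets.} Let $f^*:[0,4\pi]\to[0,\infty]$ be the nonincreasing rearrangement of $f$. Put $F(s)=\int_0^sf^*$ and $\mu(t)=|\{u>t\}|$. Every $\tau$ in the closed convex hull of $\Rr(f)$ satisfies
\begin{equation}\label{eq:layer}
\int_{\{u>t\}}\tau\le F(\mu(t)),\qquad\int u\tau=\min u+\int_{\min u}^\infty\Big(\int_{\{u>t\}}\tau\Big)dt.
\end{equation}
By Ryff's theorem \cite{Ryff}, there is a measure preserving map $m:B\to[0,4\pi]$ such that $u$ agrees a.e.\ with a nonincreasing function of $m$. The function $\tau_0=f^*\circ m\in\Rr(f)$ gives equality in the first part of \eqref{eq:layer} for every $t$. Thus it maximizes $\int u\tau$ on $\Rr(f)$.

Outside a null set, $u(y)>u(y')$ implies $\tau_0(y)\ge\tau_0(y')$. By \eqref{eq:strict}, $\tau_0$ satisfies \eqref{eq:refl}, and so $\tau_0\in\K(f)$. Therefore $\int u\sigma\ge\int u\tau_0$, and $\sigma$ gives equality in \eqref{eq:layer} for a.e.\ $t$. Taking monotone limits, we find that for all $t$
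\begin{equation}\label{eq:mass}
\int_{\{u>t\}}\sigma=F(\mu(t)),\qquad\int_{\{u\ge t\}}\sigma=F(|\{u\ge t\}|).
\end{equation}

\emph{Step 2: the level sets of $u$ are null.} Suppose that $P=\{u=t\}$ has positive measure. The gradient of a Sobolev function vanishes a.e.\ on each of its level sets. Applying this to $u$ and to $\nabla u$, we get $\Delta u=0$, that is $\sigma=\theta$, a.e.\ on $P$. By \eqref{eq:mass}, $\theta$ is the mean value of $f^*$ on the interval $(\mu(t),|\{u\ge t\}|)$.

Monotonicity along rays shows that $P\setminus B(0,r)$ is null, so $P$ meets $B(0,r)$. By \eqref{eq:order}, $\{u\ge t\}\subset B(0,3r)$. The interval above is thus contained in $(0,9\pi r^2)\subset(0,\pi/2)$. There $f^*>\theta$ by hypothesis, which is a contradiction.

\emph{Step 3: conclusion.} By Step 2, $\mu$ is continuous and we may take $m=\mu\circ u$. Then $\tau_0=f^*\circ\mu\circ u$ is a nondecreasing function of $u$. The sets $\{m<s\}$ are, up to null sets, the sets $\{u>t\}$. So \eqref{eq:mass} says that
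\[
\int g(m)\,\sigma=\int g(m)\,\tau_0
\]
when $g$ is the characteristic function of an interval $[0,s)$. By density this holds for all $g\in L^2(0,4\pi)$. The choice $g=f^*$ gives $\int\tau_0\sigma=\|\tau_0\|_2^2$, whence
\[
\|\sigma-\tau_0\|_2^2=\|\sigma\|_2^2-\|f\|_2^2\le0.
\]
Thus $\sigma=\tau_0$.

Finally, $\{\sigma>0\}$ agrees a.e.\ with a superlevel set of $u$ of area $\pi$. By \eqref{eq:order}, this set would contain a disc of radius greater than $1$ if it contained a point with $|y|>1+2r$. It would lie in a disc of radius less than $1$ if it missed a point with $|y|<1-2r$. This proves \eqref{eq:support}.
\end{proof}

\subsection{Existence of solutions}

\begin{proof}[Proof of Theorem~\ref{thm:euler}]
\emph{Step 1: choice of the constants.} Put $\eta=\frac18\lambda r^2\min_i\kappa_i^2$. Since $S$ is essential, there is a nontrivial block $N$ in the open $r$-neighborhood of $S$ with
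\[
S\subset\operatorname{int}N,\qquad\nabla W\ne0\text{ on }N\setminus S,\qquad\max_NW-\min_NW\le\eta.
\]
Fix $\chi\in C_c^\infty(\operatorname{int}N)$ equal to $1$ on an open set $V\supset S$, and let $\delta=\min_{N\setminus V}|\nabla W|>0$. Let $O$ be an open neighborhood of $N$ that is relatively compact in the domain of $W$. If $\varepsilon=\max_i\varepsilon_i$ is small, then for $z\in O$ the discs $B(z_i,2\varepsilon_i)$ lie in a fixed compact subset of $D$, and their mutual distances have a fixed positive lower bound.

For $z\in O$ and $\sigma=(\sigma_1,\dots,\sigma_n)\in\Hi=L^2(B)^n$, define
\begin{align*}
\omega_i(x)&=\kappa_i\varepsilon_i^{-2}\sigma_i\big((x-z_i)/\varepsilon_i\big),\\
R(z,\sigma)&=\sum_{i<j}\iint G\,\omega_i\otimes\omega_j-\frac12\sum_i\iint h\,\omega_i\otimes\omega_i+\sum_i\int q\,\omega_i,\\
\Psi_i(x)&=\sum_{j\ne i}\int G(x,x')\omega_j(x')\,dx'-\int h(x,x')\omega_i(x')\,dx'+q(x),
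\end{align*}
and let $p_i(y)=\kappa_i^{-1}\Psi_i(z_i+\varepsilon_iy)$ for $y\in B$. By the symmetry of $G$ and $h$,
\begin{equation}\label{eq:derivatives}
\nabla_{\sigma_i}R=\kappa_i^2p_i,\qquad\nabla_{z_i}R=\frac{\kappa_i^2}{\varepsilon_i}\int\sigma_i\nabla p_i\,dy.
\end{equation}

Only smooth kernels occur in $R$ and $p_i$. If the $\sigma_i$ are probability densities, these kernels are averaged over discs of radius at most $2\varepsilon$. Hence there is a constant $C$, independent of $\sigma$ and of the $\varepsilon_i$, such that for $z\in O$
\begin{equation}\label{eq:small}
|\chi(R-W)|+|\nabla_z(\chi(R-W))|\le C\varepsilon,\qquad\sup_B|\nabla p_i|\le C\varepsilon.
\end{equation}
We fix $\varepsilon_0$ so small that the above holds for $\varepsilon<\varepsilon_0$ and
\[
C\varepsilon_0\le\tfrac12\min\{\eta,\delta,\lambda r\}.
\]
The functions $\xi_i$ have played no role in this choice.

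\emph{Step 2: a critical point.} Let $f_i$ be the profile for which $\kappa_i\varepsilon_i^{-2}f_i(\cdot/\varepsilon_i)$ is a rearrangement of $\xi_i$. Set $\K=\K(f_1)\times\dots\times\K(f_n)$ and
\[
\Phi(z,\sigma)=W(z)+\chi(z)\big(R(z,\sigma)-W(z)\big)+\sum_i\kappa_i^2\Big(I(\sigma_i)-I(f_i)-\lambda|b(\sigma_i)|^2\Big).
\]
This is a polynomial of degree two in $\sigma$, whose coefficients are square integrable kernels depending smoothly on $z$. The corresponding operators are compact, so (H1) and (H2) hold. The cutoff gives (H3).

Theorem~\ref{thm:abstract}, applied with $\sigma_0=(f_1,\dots,f_n)$, yields a critical point $(z,\sigma)$ with $\Phi(z,\sigma)\ge\min_NW-C\varepsilon$. By Lemma~\ref{lem:riesz} and \eqref{eq:small},
\[
\lambda\kappa_i^2|b(\sigma_i)|^2\le\max_NW-\min_NW+2C\varepsilon\le2\eta,
\]
so that $|b(\sigma_i)|\le r/2$ for every $i$. Also $|\nabla W(z)|\le C\varepsilon<\delta$, and hence $z\in V$. In view of \eqref{eq:derivatives}, condition \eqref{eq:critical} now says that
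\begin{equation}\label{eq:force}
\nabla_zR(z,\sigma)=0,
\end{equation}
and that $\sigma_i$ maximizes $\tau\mapsto\int u_i\tau$ on $\K(f_i)$, where
\[
u_i(y)=\Gamma*\sigma_i(y)-2\lambda\,b(\sigma_i)\cdot y+p_i(y).
\]

\emph{Step 3: the constraints are inactive.} The sum of the last two terms of $u_i$ has Lipschitz constant at most $\frac32\lambda r$ on $B$. By Lemma~\ref{lem:hopf}, $u_i$ satisfies \eqref{eq:strict}. Furthermore $u_i\in H^2(B)$ and
\[
-\Delta u_i=\sigma_i-\theta_i,\qquad\theta_i=2\Omega\varepsilon_i^2/\kappa_i.
\]
If $\theta_i>0$, then \eqref{eq:rot} reads $|\{f_i>\theta_i\}|\ge\pi/2$. Thus Proposition~\ref{prop:linear} applies. It shows that $\omega_i$ is a rearrangement of $\xi_i$, that $\sigma_i$ satisfies \eqref{eq:support}, and that $\sigma_i$ maximizes $\int u_i\tau$ on all of $\Rr(f_i)$.

For $\varphi\in C_c^\infty(B)$, the flow $\Theta_s$ of $\nabla^\perp\varphi$ preserves area and maps $B$ to itself. Hence $s\mapsto\int(u_i\circ\Theta_s)\,\sigma_i$ is maximal at $s=0$. Since $u_i\in H^1(B)$, we may differentiate and get
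\begin{equation}\label{eq:stationary}
\int\sigma_i\,\nabla u_i\cdot\nabla^\perp\varphi\,dy=0.
\end{equation}
The support of $\sigma_i$ is compact in $B$, so \eqref{eq:stationary} holds for all $\varphi\in C^\infty(B)$.

\emph{Step 4: the barycenters vanish.} Linear functions $\varphi$ in \eqref{eq:stationary} give $\int\sigma_i\nabla u_i=0$. The term $\int\sigma_i\,(\nabla\Gamma*\sigma_i)$ is zero because $\nabla\Gamma$ is odd. The term $\int\sigma_i\nabla p_i$ is zero by \eqref{eq:derivatives} and \eqref{eq:force}. We conclude that $b(\sigma_i)=0$.

Consequently $z_i$ is the center of $\omega_i$, which proves (i) and (ii). Moreover,
\[
\psi(z_i+\varepsilon_iy)=\kappa_iu_i(y)-\frac{\kappa_i}{2\pi}\log\varepsilon_i,\qquad y\in B.
\]
As $\sigma_i$ is a nondecreasing function of $u_i$, this gives (iii) for either sign of $\kappa_i$. Rescaling \eqref{eq:stationary} and summing over $i$ gives \eqref{eq:euler}.
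\end{proof}

\section{Travelling, rotating and confined vortices}\label{sec:appl}

We say that a set $S$ of equilibria can be \emph{desingularized with arbitrary distributions} if the conclusion of Theorem~\ref{thm:euler} holds for it, for every $r\in(0,1/8]$.

\subsection{Configurations in the plane}

Let $D=\R^2=\mathbb C$ and $h=0$. Then $\Delta_{z_i}W=2\Omega\kappa_i$. In the two situations below this is nonnegative, so $W$ has no strict local maximum. For travelling configurations, the topological hypothesis turns out to be automatic.

\begin{corollary}
Let $q$ be linear and $\sum_i\kappa_i=0$. Every critical point of $W$ that is isolated modulo translations, whether degenerate or not, can be desingularized with arbitrary distributions.
\end{corollary}

\begin{proof}
We translate the critical point $z^*$ so that $z_1^*=0$. The function $W$ depends only on $w=(z_2-z_1,\dots,z_n-z_1)$, and locally it is the real part of a holomorphic function of $w$. Its gradient in $w$ is thus the complex conjugate of a holomorphic map with an isolated zero. Such a zero has nonzero Brouwer degree. By Remark~\ref{rem:essential}(i), $\{z^*\}$ is essential for $W-|z_1|^2$.

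We repeat the proof of Theorem~\ref{thm:euler} with $W-|z_1|^2$ and $R-|z_1|^2$ in the definition of $\Phi$. The only change is that \eqref{eq:force} becomes $\nabla_{z_1}R=2z_1$ and $\nabla_{z_i}R=0$ for $i\ge2$. But $R(\cdot,\sigma)$ is invariant under common translations, so $\sum_i\nabla_{z_i}R=0$. Hence $z_1=0$, and \eqref{eq:force} holds after all.
\end{proof}

\begin{corollary}
Let $n\ge2$, $\kappa_1,\dots,\kappa_n>0$, and $q=\Omega|x|^2/2$ with $\Omega>0$. For every ordering of the vortices on the real axis there is a unique critical point $x\in\R^n\subset\mathbb C^n$ of $W$ with that ordering. The circle $S=\{e^{i\alpha}x:\alpha\in\R\}$ can be desingularized with arbitrary distributions.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:collinear}, $x$ exists, is unique, and $S$ is a nondegenerate critical manifold. Remark~\ref{rem:essential}(ii) and Theorem~\ref{thm:euler} give the result.
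\end{proof}

\subsection{Bounded domains}

Let $G$ be the Dirichlet Green function of a smooth bounded domain $D$, and let $q=0$. Theorem~\ref{thm:euler} applies to every nondegenerate critical point of $W$, for any $n$. For $n=1$, the function $W$ is a negative multiple of the Robin function $h(z,z)$, which is a Morse function for generic domains \cite{MP}.

\begin{corollary}
Suppose that $D$ has $g$ holes and that its Robin function is Morse. There is $a>0$, depending only on $D$, with the following property. Every nonzero $\xi\in L^2(D)$ with $\xi\ge0$ and $|\{\xi>0\}|<a$ has at least $g+1$ steady rearrangements, each consisting of a single vortex. At least $g$ of them lie near saddle points of the Robin function.
\end{corollary}

\begin{proof}
Equation \eqref{eq:euler} is homogeneous when $q=0$, so we may assume that $\int\xi=1$. The Robin function tends to $+\infty$ at $\partial D$. By the Morse inequalities it has a minimum and at least $g$ saddle points. We apply Theorem~\ref{thm:euler} to each of these, with $r$ less than half of their mutual distances. The resulting solutions have distinct centers.
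\end{proof}

\appendix
\section{Collinear configurations}\label{app}

The following fact is classical; see Palmore \cite{Pal}. We include a proof, which adapts Conley's argument for the $n$-body problem \cite{Pac}.

\begin{lemma}\label{lem:collinear}
Let $n\ge2$, let $\Omega$ and all $\kappa_i$ be positive, and let
\[
W(z)=-\frac1{2\pi}\sum_{i<j}\kappa_i\kappa_j\log|z_i-z_j|+\frac\Omega2\sum_i\kappa_i|z_i|^2.
\]
Then $W$ has exactly one real critical point with $x_1<\dots<x_n$. The kernel of its Hessian there is spanned by the infinitesimal rotation.
\end{lemma}

\begin{proof}
On the cone $\{x_1<\dots<x_n\}$, the function $W$ is strictly convex and tends to $+\infty$ at the boundary and at infinity. It therefore has a unique critical point $x$ there. Since $W$ is invariant under complex conjugation, $x$ is critical in $\mathbb C^n$.

The Hessian at $x$ is the direct sum of the forms
\[
Q_\pm(v)=\Omega\sum_i\kappa_iv_i^2\pm\frac1{2\pi}\sum_{i<j}\kappa_i\kappa_j\frac{(v_i-v_j)^2}{(x_i-x_j)^2},\qquad v\in\R^n,
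\]
acting on real and imaginary displacements respectively. The form $Q_+$ is positive definite. The kernel of $Q_-$ is given by
\begin{equation}\label{eq:kernel}
2\pi\Omega\,v_i=\sum_{j\ne i}\kappa_j\frac{v_i-v_j}{(x_i-x_j)^2},\qquad i=1,\dots,n,
\end{equation}
and it contains $v=x$ because $x$ is critical.

Given a solution $v$, we subtract a multiple of $x$ so that $v_1\le\dots\le v_n$ and $v_k=v_{k+1}$ for some $k$. The difference of equations $k$ and $k+1$ is
\[
0=\sum_{j\ne k,k+1}\kappa_j(v_k-v_j)\Big(\frac1{(x_k-x_j)^2}-\frac1{(x_{k+1}-x_j)^2}\Big).
\]
The bracket is positive for $j<k$ and negative for $j>k+1$, so every term is nonnegative. Hence $v$ is constant, and then $v=0$ by \eqref{eq:kernel}.
\end{proof}

\end{document}
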